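\documentclass{amsart}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{corollary}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{construction}[thm]{Construction}
\numberwithin{equation}{section}
\newcommand{\C}{\mathbb C}
\newcommand{\R}{\mathbb R}
\newcommand{\bP}{\mathbf P}
\newcommand{\cA}{\mathcal A}
\newcommand{\cF}{\mathcal F}
\newcommand{\cG}{\mathcal G}
\newcommand{\cJ}{\mathcal J}
\newcommand{\cL}{\mathcal L}
\newcommand{\baL}{\overline{\mathcal L}}
\newcommand{\cM}{\mathcal M}
\newcommand{\cN}{\mathcal N}
\newcommand{\cO}{\mathcal O}
\newcommand{\cT}{\mathcal T}
\newcommand{\cV}{\mathcal V}
\newcommand{\cZ}{\mathcal Z}
\newcommand{\fg}{\mathfrak g}
\newcommand{\fp}{\mathfrak p}
\newcommand{\dbar}{\overline\partial}
\newcommand{\sm}{\smallsetminus}
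\DeclareMathOperator{\Skl}{Skl}
\DeclareMathOperator{\gr}{gr}
\DeclareMathOperator{\rk}{rk}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\wt}{wt}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\av}{av}

\begin{document}

\title{Sklyanin Algebras and Twistor Families of Hilbert Schemes}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We show that the elliptic noncommutative deformation of the projective plane acts on moduli spaces as a hyperk\"ahler rotation. The moduli space of stable modules over a three-dimensional Sklyanin algebra, with any given invariants and a given polystable restriction to the elliptic curve, carries a hyperk\"ahler metric, which is complete if there are no strictly semistable modules. An open hemisphere of its twistor family consists of moduli spaces of the same kind, among them moduli spaces of sheaves on the ordinary plane.

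In rank one, this identifies the twistor deformations of the Hilbert scheme of points on $\bP^2\sm E$ with the deformations constructed by Nevins and Stafford, answering a question of theirs. At rational points of the equator the same manifold is an algebraic integrable system.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

On the affine plane, making the coordinates noncommutative changes the complex structure of a moduli space and leaves its metric alone. The Hilbert scheme $(\mathbf A^2)^{[n]}$ has a complete hyperk\"ahler metric \cite{Na}. In a general complex structure of that metric it becomes the phase space of the Calogero--Moser system \cite{Wi}, whose points classify right ideals of the Weyl algebra \cite{BW}. Framed sheaves of higher rank behave in the same way \cite{NSc,KKO}.

The Weyl algebra comes from the most degenerate noncommutative projective plane. The generic plane comes from a Sklyanin algebra $S=\Skl(E,\cL,\sigma)$, where $E$ is an elliptic curve, $\cL$ is a line bundle of degree three and $\sigma$ is a translation. Nevins and Stafford \cite{NS} constructed the moduli spaces of modules on these planes and their Poisson structures. In rank one they obtained symplectic varieties $(\bP_S\sm E)^{[n]}$ that deform $(\bP^2\sm E)^{[n]}$. The analogy with the affine plane led them to the following problems \cite[Section~1.5]{NS}.
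\begin{enumerate}
\item Find complete hyperk\"ahler metrics on the spaces $(\bP^2\sm E)^{[n]}$.
\item Relate the twistor families of these metrics to the deformations given by Sklyanin algebras.
\item Interpret the moduli spaces in terms of integrable systems.
\end{enumerate}
We solve the first two problems, together with their analogues in every rank, and the third in rank one. The ground field is $\C$ throughout.

\subsection{Modules of Rank One}
Let $\Gamma$ be a lattice in the horizontal plane of $\R^3$, let $T=\R^3/\Gamma$, and let $t$ be the vertical coordinate. Write $S^2_+$ for the open upper hemisphere and $v_0$ for its pole. For $v\in S^2_+$ the quotient
\[
\pi_v:T\longrightarrow E_v=T/\R v
\]
is an elliptic curve, with the complex structure of the oriented plane $v^\perp$. A point $p\in T$ with $t(p)>0$ defines a translation $\sigma_v(x)=x-\pi_v(p)$ on each of these curves. Any pair $(E,\sigma)$ equals $(E_{v_0},\sigma_{v_0})$ for suitable $\Gamma$ and $p$, and the height $t(p)$ remains free. The bundle $\cL$ determines a bundle $\cL_v$ of degree three on each $E_v$ (Section~\ref{sec-twistor}). Set
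\[
S_v=\Skl(E_v,\cL_v,\sigma_v).
\]
When $\sigma_v^3=1$, the plane of $S_v$ is the ordinary plane $\bP^2\supset E_v$.

\begin{thm}[Corollary~\ref{rank-one}]\label{intro-one}
For every $n\geq1$ there is a complete hyperk\"ahler manifold $\cN_n$ of real dimension $4n$, with complex structures $I_v$ for $v\in S^2$, such that
\[
(\cN_n,I_v)\cong(\bP_{S_v}\sm E_v)^{[n]}\qquad\text{for all }v\in S^2_+ .
\]
Under this biholomorphism the holomorphic symplectic forms agree up to a nonzero constant.
\end{thm}

Since $I_{-v}=-I_v$, this also describes the lower hemisphere. If $v$ is parallel to a lift of $p$, then $\sigma_v=1$. Hence \emph{every space $(\bP_S\sm E)^{[n]}$ is a hyperk\"ahler rotation of an ordinary Hilbert scheme $(\bP^2\sm E')^{[n]}$}. In general $E'$ is not isomorphic to $E$.

To start from the Hilbert scheme, write $\R^3=\C\times\R$ and take $p=(0,\zeta)$ with $\zeta>0$. For $|\xi|<1$ and $v=(2\xi,1-|\xi|^2)/(1+|\xi|^2)$, the map $(x,t)\mapsto x-\xi^2\bar x-2\xi t$ kills $v$ and is conformal on $v^\perp$. The twistor fibre over $\xi$ is therefore the Nevins--Stafford space for
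\begin{equation}\label{explicit}
E_v=\C/\{\gamma-\xi^2\bar\gamma:\gamma\in\Gamma\},\qquad \sigma_v(x)=x+2\zeta\xi .
\end{equation}
Thus the translation moves to first order in $\xi$, and the curve moves only to second order. On the equator the curve degenerates, and integrable systems appear.

\begin{thm}[Theorem~\ref{integrable}]\label{intro-int}
Suppose that $v$ is parallel to a nonzero element of $\Gamma$. Then $(\cN_n,I_v)$ is the relative compactified Jacobian of a family of integral curves of arithmetic genus $n$ over $\C^n$. The proper map $\cN_n\to\C^n$ has Lagrangian fibres. Consequently every space $(\bP_S\sm E)^{[n]}$ admits special Lagrangian torus fibrations.
\end{thm}

\subsection{Higher Rank}
Let $\cM^s_S(r,c_1,\chi)$ be the moduli space of stable torsion-free modules of rank $r$, first Chern class $c_1$ and Euler characteristic $\chi$. For a vector bundle $H$ on $E$, let $\cM_S(H)$ be the locus of modules whose restriction to $E$ is isomorphic to $H$, with its reduced structure. These loci give the symplectic leaves studied in \cite[Theorem~9.4]{NS}.

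\begin{thm}[Theorem~\ref{main} and Proposition~\ref{forms}]\label{intro-main}
Suppose that $H$ is polystable and that $\cM_S(H)$ is nonempty. Choose $\Gamma$ and $p$ as above.
\begin{enumerate}
\item $\cM_S(H)$ is smooth and has a hyperk\"ahler metric for which $I_{v_0}$ is the given complex structure.
\item For every $v\in S^2_+$ one has $(\cM_S(H),I_v)\cong\cM_{S_v}(H_v)$, with the same invariants $r,c_1,\chi$ and with $H_v$ polystable. The symplectic forms agree up to a nonzero constant. For infinitely many $v$ this is a moduli space of sheaves on the ordinary plane.
\item The metric is complete if every semistable module with these invariants and with restriction $H$ is stable. This holds if $\gcd(r,c_1,\chi)=1$.
\end{enumerate}
\end{thm}

\subsection{Earlier Work and Methods}
Tian and Yau \cite{TY} constructed a complete hyperk\"ahler metric on $\bP^2\sm E$, and Collins, Jacob and Lin \cite{CJL} found special Lagrangian fibrations for it. We do not use these results. Instead we identify $\cM_S(H)$ with a moduli space of monopoles on $T$. The starting point is the observation of \cite[Section~9]{NS} that a module is determined by the restriction of its monad to $E$. This restriction is a filtration of a trivial bundle whose graded pieces have \emph{increasing} slopes. We realize it as the filtration by growth rate for a scattering equation, in the manner of Hitchin \cite{Hi1} and Jarvis \cite{Ja}. Scattering along parallel lines of direction $v$ produces a module over $S_v$.

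Monopoles on $T$ and their spectral curves were studied by Cherkis and Ward \cite{CW}; see \cite{CC} for the expected asymptotics of the metrics. Kontsevich and Soibelman related bundles with two filtrations of increasing slopes to $q$-difference modules (see \cite{BP}), and Mochizuki \cite{Mo2} related both to monopoles of bounded curvature. As a bijection of sets, Theorem~\ref{bijection} is in essence a case of their correspondence. We need exponential decay and control in families, so we derive it from Mochizuki's general existence theorem \cite{Mo1}.

Sections~\ref{sec-moduli} and~\ref{sec-scatter} construct the monopole moduli spaces and prove completeness. Section~\ref{sec-twistor} matches their stability condition with Gieseker stability for Sklyanin modules in all directions $v$ at once. Section~\ref{sec-int} treats the equator.

\subsection{Further Directions}
We identify the twistor family fibre by fibre, and we do not treat the irrational points of the equator. Nor do we study the metrics at infinity. In particular, we do not compare the metric on $\cN_1$ with that of \cite{TY}. We expect Theorem~\ref{intro-int} to extend to higher rank.

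\section{Background Material}

This section recalls the results that we quote and fixes our conventions for monopoles.

\subsection{Modules and Monads}
Let $S=\Skl(E,\cL,\sigma)$ and $\baL=(\sigma^{-1})^*\cL$. After shifting modules we may assume that $-r<c_1\leq0$. Set
\[
d_{-1}=2c_1+r-\chi,\qquad d_0=3c_1+3r-2\chi,\qquad d_1=c_1+r-\chi,
\]
and consider complexes on $E$ of the form
\begin{equation}\label{monad}
\cL^*\otimes\C^{d_{-1}}\xrightarrow{\ \alpha\ }\cO_E\otimes\C^{d_0}\xrightarrow{\ \beta\ }\baL\otimes\C^{d_1}.
\end{equation}
A \emph{subcomplex} is one defined by subspaces of the $\C^{d_i}$. If these have dimensions $d_i'$, its invariants are
\[
r'=d_0'-d_{-1}'-d_1',\qquad c_1'=d_{-1}'-d_1',\qquad \chi'=d_0'-3d_1'.
\]
The complex is \emph{stable} if $(rc_1'-r'c_1,\ r\chi'-r'\chi)<(0,0)$ lexicographically for every proper nonzero subcomplex. It is \emph{semistable} if the weak inequality holds.

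\begin{prop}[\cite{NS}]\label{NSfacts}
\begin{enumerate}
\item (Semi)stable modules with invariants $r,c_1,\chi$ correspond to (semi)stable complexes \eqref{monad}. In such a complex $\alpha$ is injective and $\beta$ is surjective, and the middle cohomology is the restriction of the module to $E$.
\item $\cM^s_S(r,c_1,\chi)$ is the quotient of the variety of stable complexes by changes of basis. The quotient map has local holomorphic sections.
\item For $(r,c_1,\chi)=(1,0,1-n)$ and $H=(\cL\otimes\baL^*)^{\otimes n}$, the variety $\cM_S(H)$ is $(\bP_S\sm E)^{[n]}$. It is nonempty and smooth of dimension $2n$.
\end{enumerate}
\end{prop}

Part (1) is \cite[Lemma~2.6 and Propositions~6.20 and~9.2]{NS}. Part (2) follows from \cite[Theorem~7.10 and Section~8.1]{NS}, and part (3) from \cite[Corollary~6.6 and Theorem~8.11]{NS}.

When the cohomology of \eqref{monad} is locally free, the complex is the same thing as the filtration $\operatorname{im}\alpha\subset\ker\beta\subset V=\cO_E^{d_0}$ by subbundles, up to changes of basis. Let $\fp\subset\End V$ be the bundle of endomorphisms preserving this filtration, $\mathfrak n$ its nilradical and $\mathfrak l=\fp/\mathfrak n$. The proof of \cite[Theorem~9.4]{NS} computes the mapping cone of the Poisson tensor $H^0(\fp^*)\to H^1(\fp)$. It shows that this tensor is, up to sign, the connecting homomorphism of
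\begin{equation}\label{poisson}
0\longrightarrow\fp\longrightarrow\End V\oplus\mathfrak l\longrightarrow\fp^*\longrightarrow0 .
\end{equation}
Here $f\mapsto(f,\gr f)$, and $(u,l)$ maps to the functional $f\mapsto\tr(uf)-\tr(l\gr f)$.

\subsection{Monopoles}
Rescale so that $\Gamma$ has covolume $2\pi$, and let $x,y$ be horizontal coordinates. Let $X=T\times S^1$, with $\theta$ the coordinate on $S^1$. This is a flat hyperk\"ahler manifold: $I_vv=\partial_\theta$ and $I_vv'=v\times v'$ for $v'\perp v$. Write $\Lambda_v$ for contraction with the K\"ahler form $\omega_v$. A \emph{slice} is a level set of $t$.

All bundles, sections and connections on $X$ are assumed to be $S^1$-invariant. For a unitary connection $A$ we then have $\nabla_\theta=i\phi$ with $\phi$ Hermitian. We call $A$ a \emph{monopole} if it is anti-self-dual. For any one $v$, this means that $F_A^{0,2}=0$ for $I_v$ and $\Lambda_vF_A=0$. A monopole is \emph{irreducible} if its only parallel endomorphisms are scalars.

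If $F_A^{0,2}=0$ for $I_v$, then holomorphic sections satisfy the \emph{scattering equation}
\begin{equation}\label{scatter}
\nabla_vs=\phi s .
\end{equation}
For $v\in S^2_+$ the map $X\to E_v$ is a principal $\C^*$-bundle. The solutions of \eqref{scatter} form a holomorphic bundle on $E_v$, whose pullback is the given bundle on $X$.

For $\mu\in\mathbb Q$ and $\beta\in\R$, take a Hermitian bundle on $\R^2/\Gamma$ with a connection of curvature $-i\mu\,dx\wedge dy$ times the identity. Pull it back to $T$ and set $\phi=\mu t+\beta$. The result $G$ is a monopole, which we call \emph{homogeneous of slope $\mu$ and mass $\beta$}. For $v\in S^2_+$ the associated bundle $G_v$ on $E_v$ is projectively unitary flat, and so polystable of slope $\mu$. By the Narasimhan--Seshadri theorem, every polystable bundle on $E_{v_0}$ has the form $G_{v_0}$, and the mass may be prescribed. The assignment $G\mapsto G_v$ commutes with duals, tensor products and translations of $T$.

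\subsection{Analytic Stability}
Let $v\in S^2$ and let $(W,h_0)$ be an $I_v$-holomorphic Hermitian bundle on $X$ with $\Lambda_vF=O(e^{-\delta|t|})$ for some $\delta>0$. For an invariant saturated subsheaf $W'$, with orthogonal projection $\varpi$, put
\[
\deg_{an}W'=\int_X\big(\tr(\varpi\, i\Lambda_vF)-|\dbar\varpi|^2\big)\in[-\infty,\infty).
\]
We call $W$ \emph{analytically stable} if $\deg_{an}W=0$ and $\deg_{an}W'<0$ whenever $0<\rk W'<\rk W$.

\begin{thm}[{\cite[Theorem~2.5]{Mo1}}]\label{mochizuki}
If $(W,h_0)$ is analytically stable, then $W$ has an invariant metric $h$, mutually bounded with $h_0$, such that $\det h=\det h_0$ and $\Lambda_vF_h$ is scalar.
\end{thm}

The hypothesis on the base in \cite[Assumption~2.1]{Mo1} holds for $X$ with the weight $e^{-\delta|t|}$, by the maximum principle on the two ends and the mean value inequality.

\section{Moduli Spaces of Monopoles}\label{sec-moduli}

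In this section we construct a hyperk\"ahler moduli space of monopoles with prescribed ends, and show how to produce holomorphic maps into it. Here $v$ may be any point of $S^2$.

\begin{defn}
A \emph{type} $G$ is a pair of direct sums $G^\pm=\bigoplus_iG_i^\pm$, where $G_i^\pm$ is homogeneous of slope $\mu_i^\pm$ and mass $\beta_i^\pm$, and $\mu_1^\pm<\mu_2^\pm<\cdots$. We require each of the numbers $\sum\rk G_i^\pm$, $\sum\mu_i^\pm\rk G_i^\pm$ and $\sum\beta_i^\pm\rk G_i^\pm$ to be independent of the sign.
\end{defn}

Let $W$ be a Hermitian bundle with a connection $A_0$ that agrees with $G^\pm$ for $\pm t\geq1$. Write $\nabla=\nabla_{A_0}$. The curvature of $A_0$ and all its derivatives are bounded, so Sobolev inequalities and interior elliptic estimates hold uniformly on $X$.

Let $\|\cdot\|_t$ be the $L^2$ norm on a slice. On the ends, let $\Pi$ be the slicewise orthogonal projection onto the parallel endomorphisms of $G^\pm$, and put $u^\perp=u-\Pi u$. There are $\lambda>0$ and $t_0\geq1$ such that sections $u$ of $\End W$ satisfy
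\begin{equation}\label{gap}
\lambda^2\|u^\perp\|_t^2\leq\|\nabla_xu\|_t^2+\|\nabla_yu\|_t^2+\|\nabla_\theta u\|_t^2\qquad\text{for }|t|\geq t_0 .
\end{equation}
Indeed, each diagonal block is a fixed flat bundle on a torus, while on an off-diagonal block $\nabla_\theta$ is multiplication by a scalar that grows linearly in $t$. We decrease $\lambda$ so that $\lambda\leq|\gamma|$ for all nonzero $\gamma\in\Gamma$, and fix $0<\delta<\lambda$.

Let $L^2_{j,\delta}$ be the space of sections $u$ with $e^{\delta|t|}\nabla^iu\in L^2$ for $i\leq j$. A monopole $A$ \emph{has type $G$} if there is a connection $A_0$ as above with $A-A_0\in L^2_{j,\delta}$ for all $j$. Let $\cN=\cN(G)$ be the set of isomorphism classes of irreducible monopoles of type $G$.

Fix $k\geq4$ and let $\cA=A_0+L^2_{k,\delta}$, an affine space of unitary connections. Let $\fg_\C$ be the space of endomorphisms $u$ with $\nabla u\in L^2_{k,\delta}$. By \eqref{gap}, it is the sum of $L^2_{k+1,\delta}$ and a finite-dimensional space of sections that are parallel on the ends. It is therefore a Banach algebra. Let $\cG_\C$ be its group of units, $\cG$ the unitary subgroup and $\fg$ the Lie algebra of $\cG$. These spaces do not change if $A_0$ is replaced by another smooth connection with the same asymptotics.

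\subsection{The Hyperk\"ahler Structure}

\begin{lemma}\label{laplace}
For $A\in\cA$ the operator $\nabla_A^*\nabla_A:\fg_\C\to L^2_{k-1,\delta}$ is Fredholm. Its kernel is the space of parallel endomorphisms, and its image is the $L^2$-orthogonal complement of that space.
\end{lemma}

\begin{proof}
Let $\eta(t)\geq0$ be a compactly supported function that equals $1$ for $|t|\leq t_0+1$. We claim that $\nabla^*\nabla+\eta$ is bijective. It is injective by integration by parts.

Let $f\in L^2_{k-1,\delta}$ and put $Q(u)=\int|\nabla u|^2+\eta|u|^2$. Since $\|u\|_t^2\leq C(1+|t|)Q(u)$, the Riesz representation theorem gives a weak solution of $\nabla^*\nabla u+\eta u=f$ with $Q(u)<\infty$. On the ends $\Pi$ commutes with $\nabla^*\nabla$. Hence $(\Pi u)''=-\Pi f$ for large $|t|$, and since $(\Pi u)'\in L^2$ we get $(\Pi u)'\in L^2_{k,\delta}$.

By \eqref{gap}, $u^\perp\in L^2$ on the ends. Let $g$ be $e^{\delta\min(|t|,R)}$ times a fixed cutoff function that vanishes near the support of $\eta$. Then
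\[
\lambda^2\int|gu^\perp|^2\leq\int|\nabla(gu^\perp)|^2=\operatorname{Re}\int g^2\langle f,u^\perp\rangle+\int|dg|^2|u^\perp|^2 .
\]
As $|dg|\leq\delta g$ off a fixed compact set, this bounds $\|gu^\perp\|_{L^2}$ independently of $R$. Elliptic estimates now give $u\in\fg_\C$, which proves the claim.

The operator $\nabla_A^*\nabla_A$ is a compact perturbation of $\nabla^*\nabla+\eta$, as one sees by approximating $A-A_0$ by smooth compactly supported forms. So it is Fredholm of index zero. Integration by parts identifies the kernel and shows that the image is orthogonal to it.
\end{proof}

\begin{prop}\label{HK}
$\cN$ is a finite-dimensional hyperk\"ahler manifold in the $L^2$ metric. Its tangent space at $A$ is $\cT_A=\{a\in L^2_{k,\delta}:d_A^*a=0,\ d_A^+a=0\}$.
\end{prop}

\begin{proof}
Let $I_0=1$, and let $I_1,I_2,I_3$ be the complex structures of an orthonormal frame, acting on $1$-forms. Up to sign and scale, the components of $(d_A^*,d_A^+)$ are the four operators $d_A^*I_j$. Since $F_A^+=0$, we have $d_A^*I_jd_A=0$ for $j\neq0$. Lemma~\ref{laplace} therefore gives an $L^2$-orthogonal decomposition into closed subspaces
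\begin{equation}\label{hodge}
T_A\cA=\cT_A\oplus\bigoplus_{j=0}^3I_jd_A\fg .
\end{equation}
Each of the three components of $F^+$ maps $\cA$ to the space of $f\in L^2_{k-1,\delta}$ with $\int\tr f=0$. By the same lemma, the derivative of $F^+$ at $A$ is onto three copies of this space. Hence the solutions of $F^+=0$ form a submanifold near $A$.

The operator $\nabla_A:\fg_\C\to L^2_{k,\delta}$ has closed range and kernel $\C$. The usual slice argument \cite[Section~4.2]{DK} now shows that the irreducible solutions form a principal $\cG/U(1)$-bundle over a Hausdorff manifold. Charts are given by the small solutions $A+a$ with $d_A^*a=0$, and these have type $G$ by elliptic regularity.

The space $\cT_A$ has finite dimension. Indeed, its elements satisfy a Weitzenb\"ock equation $\nabla_A^*\nabla_Aa=F_A*a$, in which $F_A$ acts by commutators. On the ends $F_{A_0}$ acts by zero on diagonal blocks, and $|a|\leq C|\nabla a|/|t|$ on the other blocks. So $a\mapsto F_A*a$ is compact from $L^2_{k+1,\delta}$ to $L^2_{k-1,\delta}$, and Lemma~\ref{laplace} applies to the components of $a$.

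Each $I_v$ preserves $\cT_A$. By \eqref{hodge}, the form $\langle I_va,b\rangle_{L^2}$ on $\cN$ pulls back to the restriction of a constant form on $\cA$, so it is closed. Thus $\cN$ is hyperk\"ahler by \cite[Lemma~6.8]{Hi2}.
\end{proof}

\subsection{Holomorphic Structures}
Identify $\cA$ with a complex affine space of $\dbar$-operators for $I_v$, so that $\cG_\C$ acts on it. Let $\cZ_v\subset\cA$ be the locus where $F^{0,2}=0$. Let $\cZ_v^s\subset\cZ_v$ be the union of the $\cG_\C$-orbits of irreducible monopoles of type $G$.

\begin{lemma}\label{charts}
\begin{enumerate}
\item Two monopoles related by a bounded $I_v$-holomorphic isomorphism are isomorphic.
\item $\cZ_v^s$ is open in $\cZ_v$ and is a complex submanifold of $\cA$. The map $q_v:\cZ_v^s\to(\cN,I_v)$ that sends each point to the monopole in its orbit is a holomorphic submersion.
\end{enumerate}
\end{lemma}

\begin{proof}
(1) Such an isomorphism $g$ satisfies $\Delta|g|^2=2|\nabla g|^2$, where $\Delta$ is the Euclidean Laplacian. The average of $|g|^2$ over slices is then bounded and convex, hence constant. So $g$ is parallel, and $g(g^*g)^{-1/2}$ is the required isomorphism.

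(2) By (1), $q_v$ is well defined. By $\cG_\C$-invariance it is enough to work near a monopole $A$. The two components of $F^+$ that make up $F^{0,2}$ have surjective derivative, as above, so $\cZ_v$ is a complex submanifold there. The derivative at $0$ of $u\mapsto\Lambda_vF(e^{iu}\cdot A)$ on $\fg/i\R$ is $\pm\nabla_A^*\nabla_A$. By Lemma~\ref{laplace} and the implicit function theorem, $\cZ_v^s$ is open and $q_v$ is smooth. The derivative of $q_v$ at $A$ is the projection
\[
\cT_A\oplus d_A\fg\oplus I_vd_A\fg\longrightarrow\cT_A,
\]
which is complex linear and onto.
\end{proof}

\begin{prop}\label{existence}
Let $A'\in\cZ_v$ be smooth and analytically stable. Suppose that $A'-A_0$ and all its derivatives are $O(e^{-\lambda|t|})$. Then the orbit $\cG_\C\cdot A'$ contains a monopole of type $G$.
\end{prop}

\begin{proof}
Apply Theorem~\ref{mochizuki}. Then remove the trace of $\Lambda_vF_h$ by a bounded conformal change, using Lemma~\ref{laplace} for scalars and the equation $\deg_{an}W=0$. We obtain $h=h_0f$ with $\Lambda_vF_h=0$, where $f$ and $f^{-1}$ are bounded. The connection $f^{1/2}\cdot A'$ is a monopole. It remains to prove that $\nabla f\in L^2_{j,\delta}$ for all $j$. We treat the end $t\to+\infty$.

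By the interior estimate of Bando and Siu \cite[Proposition~1]{BS} and elliptic regularity, all derivatives of $f$ are bounded. The equation $\Lambda_v(F_{A'}+\dbar(f^{-1}\partial f))=0$ gives, as in \cite[Lemma~3.1]{Si},
\begin{equation}\label{f-eqn}
|\nabla^*\nabla f|\leq C(|\nabla f|^2+e^{-\lambda t}),\qquad
\Delta\tr f\geq C^{-1}|\nabla f|^2-Ce^{-\lambda t}.
\end{equation}
Put $m(t)=\int_t^\infty\|\nabla f\|_\tau^2\,d\tau$. Integrate the second inequality over slices. Since $\tr f$ is bounded, we get $\int^\infty t\|\nabla f\|_t^2\,dt<\infty$, so that $m$ is integrable. Interpolation and \eqref{gap} then show that $\nabla f$ and $f^\perp$ tend to zero uniformly.

Pair $\nabla^*\nabla f$ with $f^\perp$ and integrate by parts over $[t,\infty)$. By \eqref{gap} the boundary term is at most $\|\nabla f\|_t^2/2\lambda$. Thus \eqref{f-eqn} gives
\[
\int_t^\infty\|\nabla f^\perp\|_\tau^2\,d\tau\leq-\frac{m'(t)}{2\lambda}+o(1)\,m(t)+Ce^{-\lambda t}m(t)^{1/2}.
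\]
Next apply $\Pi$ to $\nabla^*\nabla f$ and integrate from infinity. This gives $|(\Pi f)'|\leq C(m+e^{-\lambda t})$. Since $m$ is decreasing and integrable,
\[
\int_t^\infty\|\nabla\Pi f\|_\tau^2\,d\tau\leq o(1)\,m(t)+Ce^{-2\lambda t}.
\]
Adding the two estimates, we find for any $\epsilon>0$ and all large $t$ that
\[
(1-\epsilon)m\leq-m'/2\lambda+C_\epsilon e^{-2\lambda t}.
\]
Hence $m=O(e^{-2(1-\epsilon)\lambda t})$. By interpolation, $\nabla f$ and all its derivatives are $O(e^{-\delta't})$ for every $\delta'<\lambda$.
\end{proof}

\section{From Monopoles to Filtered Bundles and Back}\label{sec-scatter}

We now describe the points of $\cN$ algebraically and use this description to prove completeness. Fix $v\in S^2_+$, put $c=1/dt(v)$, and let
\[
P_i^\pm(t)=c\big(\tfrac12\mu_i^\pm t^2+\beta_i^\pm t\big).
\]
The solutions of \eqref{scatter} for $G_i^\pm$ have norm proportional to $e^{P_i^\pm(t)}$.

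\begin{defn}
A \emph{filtered bundle of type $G_v$} is a vector bundle $V$ on $E_v$ with two filtrations by subbundles $0\subset V_1^\pm\subset V_2^\pm\subset\cdots\subset V$ such that $\gr_i^\pm V\cong(G_i^\pm)_v$. The isomorphisms are not part of the data.

For a subbundle $V'\subset V$ put $r_i^\pm=\rk\gr_i^\pm V'$. Since the bundles $(G_i^\pm)_v$ are semistable,
\begin{equation}\label{degree}
\deg V'\leq\sum_i\mu_i^\pm r_i^\pm .
\end{equation}
We call $V'$ \emph{admissible} if equality holds for both signs, and then set
\[
\wt V'=\sum_i\beta_i^+r_i^+-\sum_i\beta_i^-r_i^- .
\]
The filtered bundle is \emph{stable} if $\wt V'>0$ for every proper nonzero admissible $V'$, and \emph{semistable} if $\wt V'\geq0$.
\end{defn}

\subsection{Scattering}

\begin{lemma}\label{levinson}
Let $A\in\cZ_v$ and let $V$ be the bundle of solutions of \eqref{scatter}. For each sign there is a $C^1$ splitting $V=\bigoplus_i(G_i^\pm)_v$ with the following properties.
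\begin{enumerate}
\item The norm of $s=\sum s_i$ at height $t$ is uniformly comparable to $\sum e^{P_i^\pm(t)}|s_i|$ for $\pm t\geq0$.
\item The partial sums $V_i^\pm$ are holomorphic subbundles, and the induced maps $(G_i^\pm)_v\to\gr_i^\pm V$ are holomorphic isomorphisms.
\item Locally on $\cZ_v$, the splitting depends holomorphically on $A$.
\end{enumerate}
Thus $V$ is a filtered bundle of type $G_v$. Its isomorphism class depends only on the $\cG_\C$-orbit of $A$.
\end{lemma}

\begin{proof}
We treat the sign $+$ and omit it. Trivialize $W$ on the end by $A_0$-parallel transport in the direction $v$. Then \eqref{scatter} becomes $s'=(P'+b)s$, where $P=\bigoplus P_i$, and the holomorphic structure on the slice at height $t$ becomes $\dbar_0+a(t)$. Here $\dbar_0$ is the operator of $\bigoplus(G_i)_v$. The terms $a$ and $b$ are complex linear in $A-A_0$ and decay exponentially in $C^1(E_v)$.

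We look for a fundamental solution $g(t)e^{P(t)}$ by Levinson's method. Put $P_{ij}=P_i-P_j$ and consider
\[
g_{ij}(t)=\delta_{ij}+\int_{*}^te^{P_{ij}(t)-P_{ij}(\tau)}(bg)_{ij}(\tau)\,d\tau ,
\]
where $*=\infty$ if $i\geq j$ and $*=t_1$ if $i<j$. For $t_1$ large, the exponential factors are at most $1$ and the right side is a contraction on bounded $C^1(E_v)$-valued functions of $t\geq t_1$. The fixed point depends holomorphically on $A$. By dominated convergence, $g(t)\to1$ in $C^1(E_v)$. This gives the splitting, with properties (1) and (3).

In this splitting the holomorphic structure of $V$ is $\dbar_0+B$, where
\[
B=e^{-P}\big(g^{-1}\dbar_0g+g^{-1}ag\big)e^{P}
\]
for every large $t$. Letting $t\to\infty$ gives $B_{ij}=0$ for $i\geq j$, which is (2). Finally, (1) characterizes the filtration by growth rates, and $\cG_\C$ preserves these.
\end{proof}

\begin{construction}\label{model}
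Conversely, let $V$ be a filtered bundle of type $G_v$. Choose smooth splittings of the two filtrations that induce holomorphic isomorphisms $\gr_i^\pm V\cong(G_i^\pm)_v$. Give the pullback of $V$ to $X$ a metric that equals $\bigoplus e^{2P_i^\pm(t)}h_i^\pm$ for $\pm t\geq1$, where $h_i^\pm$ is the metric of $G_i^\pm$ at $t=0$. On an end, the Chern connection $A'$ differs from the model by the form with $(0,1)$-part $e^PBe^{-P}$, where $B$ is strictly upper triangular. This form and its derivatives are $O(e^{-\epsilon t^2})$ for some $\epsilon>0$. So $A'\in\cZ_v$, and its filtered bundle is $V$.

The construction works locally in families. If the splittings vary with a parameter, identify each of them with the central one by a smooth automorphism close to $1$, and interpolate between the two automorphisms with a cutoff function of $t$. The resulting map to $\cZ_v$ is holomorphic if the data vary holomorphically, and continuous if they vary continuously in $C^\infty$.
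\end{construction}

The link between the two notions of stability is a convex function. Let $A$ be any smooth connection with $F_A^{0,2}=0$, and let $V'$ be a subbundle of its bundle of solutions. Choose a nonzero meromorphic section $s$ of $\det V'$. Writing $\av_t$ for the average over a slice, put
\[
\psi(t)=\av_t\log|s|-\tfrac c2(\deg V')\,t^2 .
\]
Off the divisor of $s$ we have $\Delta\log|s|=-i\Lambda_vF_{\det V'}$. The divisor lifts to lines in $T$ of length $c$ per unit height, and so contributes $c\deg V'$ to the average of $\Delta\log|s|$. Therefore
\begin{equation}\label{convex}
\psi''(t)=\av_t\big(|\dbar\varpi|^2-\tr(\varpi\, i\Lambda_vF_A)\big).
\end{equation}

\begin{lemma}\label{an-degree}
Let $A\in\cZ_v$ be smooth. Then $\deg_{an}V'=-\infty$ if $V'$ is not admissible. Otherwise $\deg_{an}V'=-\kappa\wt V'$, for a constant $\kappa>0$.
\end{lemma}

\begin{proof}
Use the splitting of Lemma~\ref{levinson}. The component of $s$ in $\bigotimes_i\bigwedge^{r_i^\pm}(G_i^\pm)_v$ is a nonzero meromorphic section, and the other components grow more slowly. Hence
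\begin{equation}\label{asympt}
\psi(t)=\sum_ir_i^\pm P_i^\pm(t)-\tfrac c2(\deg V')\,t^2+O(1)\qquad\text{as }t\to\pm\infty .
\end{equation}
By \eqref{convex}, $\psi''$ is bounded below by an integrable function. So $\psi'$ has limits at $\pm\infty$, possibly infinite, and $\deg_{an}V'$ is a negative multiple of $\psi'(\infty)-\psi'(-\infty)$. By \eqref{asympt} and \eqref{degree}, this difference is $c\wt V'$ if $V'$ is admissible and $+\infty$ otherwise.
\end{proof}

\begin{thm}\label{bijection}
For every $v\in S^2_+$, scattering gives a bijection from $\cN$ to the set of isomorphism classes of stable filtered bundles of type $G_v$. The inverse sends $V$ to $q_v(A')$, with $A'$ as in Construction~\ref{model}.
\end{thm}

\begin{proof}
For a monopole, $\deg_{an}V'=-\int|\dbar\varpi|^2$. This is nonpositive, and it vanishes exactly when $\varpi$ is parallel. By Lemma~\ref{an-degree}, a monopole of type $G$ is therefore irreducible if and only if its filtered bundle is stable.

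An isomorphism of filtered bundles is bounded on $X$ by Lemma~\ref{levinson}(1). So the map is injective by Lemma~\ref{charts}(1).

Now let $V$ be stable. The invariant saturated subsheaves of its pullback are the pullbacks of subbundles of $V$, and $V$ itself is admissible of weight zero. Thus $A'$ is analytically stable by Lemma~\ref{an-degree}. Proposition~\ref{existence} gives a monopole with filtered bundle $V$, and it is irreducible by the first paragraph.
\end{proof}

\subsection{Completeness}

\begin{thm}\label{complete}
Suppose that, for some $v\in S^2_+$, every semistable filtered bundle of type $G_v$ is stable. Then $\cN$ is complete.
\end{thm}

\begin{proof}
We show that a smooth path $[0,1)\to\cN$ of finite length has a limit. Lift it to a path of monopoles $A_\tau$ with $a=\dot A_\tau\in\cT_{A_\tau}$. Then $\int_0^1\|a\|_{L^2}\,d\tau<\infty$.

\emph{Step 1: the connections converge.} Let $\eta(t)$ be any translate of a fixed bump function, and write $F=F_{A_\tau}$. By anti-self-duality,
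\[
\frac d{d\tau}\int\eta^2|F|^2=\frac d{d\tau}\int\eta^2\tr(F\wedge F)=-4\int\eta\,d\eta\wedge\tr(a\wedge F).
\]
The right side is at most $C\|a\|_{L^2}\|\eta F\|_{L^2}$. Hence $\|\eta F\|_{L^2}$ is bounded independently of $\tau$ and of the translate.

Because $F$ is $S^1$-invariant, the energy in a ball of small radius $\epsilon$ is then at most $C\epsilon$. Uhlenbeck's small energy estimate \cite[Sections~2.3 and~4.4]{DK} bounds $F$ and all its covariant derivatives uniformly. The elliptic system $d_{A_\tau}^*a=d_{A_\tau}^+a=0$ now gives
\[
\sup_X|\nabla_{A_\tau}^ja|\leq C_j\|a\|_{L^2},
\]
with $C_j$ independent of $\tau$. By induction on $j$, the forms $\nabla^j(A_\tau-A_0)$ converge uniformly as $\tau\to1$, where $A_0$ still denotes the reference connection. The limit $A_1$ is a monopole, and $A_1-A_0\to0$ at infinity. We do not yet know that this decay is exponential.

\emph{Step 2: the filtrations converge.} Let $V^\tau$ be the bundle of solutions for $A_\tau$, viewed as a holomorphic structure on $W|_{t=0}$. On the positive end, the scattering equations are $s'=(P'+b_\tau)s$, where $b_\tau\to b_1$ uniformly and $b_1\to0$ at infinity.

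Fix $i$ and multiply solutions by $e^{-(P_i+P_{i+1})/2}$. For large $t$, the unperturbed equation then contracts the first $i$ blocks and expands the others, at rates of order $t$. Its Green's operator on bounded functions on $[t,\infty)$ has norm $O(1/t)$. By the contraction argument for exponential dichotomies \cite{Co}, the bounded solutions of the perturbed equation form, at height $t$, the graph over the first $i$ blocks of a map of norm $O(1/t)$. This map depends continuously on $b_\tau$ in the uniform norm.

For $\tau<1$ the graphs are the steps of the filtration of $V^\tau$. So the filtrations converge uniformly to a filtration of $V^1$. Using local holomorphic frames that converge with $\tau$, Weierstrass's theorem shows that the limit is holomorphic and the convergence is smooth. The same holds at the negative end.

For $s\in(V^1)_i^+$, the bound on the graph gives $\frac d{dt}\log|s|\leq P_i'+o(1)$, and similarly at the negative end. Consequently the function $\psi$ of a subbundle $V'\subset V^1$ satisfies
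\begin{equation}\label{upper}
\psi(t)\leq\sum_ir_i^\pm P_i^\pm(t)-\tfrac c2(\deg V')\,t^2+o(|t|)\qquad\text{as }t\to\pm\infty .
\end{equation}

\emph{Step 3: $V^1$ is stable of type $G_v$.} By \eqref{convex}, $\psi$ is convex, so it lies above an affine function. Comparing with \eqref{upper}, we see that \eqref{degree} holds for every $V'\subset V^1$, and that $\wt V'\geq0$ when both inequalities are equalities.

The degrees of the filtration steps do not depend on $\tau$. Applying \eqref{degree} to subbundles lying between two consecutive steps, we find that $\gr_i^\pm V^1$ is semistable of slope $\mu_i^\pm$. For each stable summand $U$ of $(G_i^\pm)_v$, semicontinuity gives
\[
\dim\Hom(U,\gr_i^\pm V^1)\geq\dim\Hom(U,(G_i^\pm)_v).
\]
Thus the socle of $\gr_i^\pm V^1$ contains $(G_i^\pm)_v$. The ranks and degrees agree, so $\gr_i^\pm V^1\cong(G_i^\pm)_v$. Hence $V^1$ is semistable of type $G_v$, and it is stable by hypothesis.

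\emph{Step 4: the path converges.} The spaces $\Hom((G_i^\pm)_v,\gr_i^\pm V^\tau)$ now have constant dimension for $\tau\leq1$, so they vary continuously. We may therefore apply Construction~\ref{model} continuously near $\tau=1$, obtaining $A_\tau'\to A_1'$ in $\cZ_v^s$. By Theorem~\ref{bijection} our path is $q_v(A_\tau')$, and this converges to $q_v(A_1')$.
\end{proof}

\section{Twistor Families and Sklyanin Algebras}\label{sec-twistor}

This section proves Theorems~\ref{intro-one} and~\ref{intro-main}. Fix $S=\Skl(E,\cL,\sigma)$, invariants with $-r<c_1\leq0$, and a polystable bundle $H$ with $\cM_S(H)\neq\emptyset$. Then $H$ has slope $\mu=3c_1/r\in(-3,0]$. Choose $\Gamma$ and $p$ as in the introduction, and define four homogeneous monopoles.
\begin{itemize}
\item $\mathsf O$ is the trivial line bundle, with slope and mass zero.
\item $\mathsf L$ has slope $3$ and mass zero, and $\mathsf L_{v_0}=\cL$.
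\item $\overline{\mathsf L}$ is the pullback of $\mathsf L$ under translation by $p$. It has mass $3t(p)$.
\item $\mathsf H$ has slope $\mu$ and mass $-3t(p)d_1/r$, and $\mathsf H_{v_0}=H$.
\end{itemize}
Put $\cL_v=\mathsf L_v$ and $H_v=\mathsf H_v$. Since scattering commutes with translations,
\begin{equation}\label{key}
\overline{\mathsf L}_v=(\sigma_v^{-1})^*\cL_v\qquad\text{for every }v\in S^2_+ .
\end{equation}
This identity is the reason that a single moduli space of monopoles serves all the algebras $S_v$. Consider the type
\begin{equation}\label{type}
G^-=\mathsf O^{\oplus d_0},\qquad G^+=(\mathsf L^*)^{\oplus d_{-1}}\oplus\mathsf H\oplus\overline{\mathsf L}^{\oplus d_1}.
\end{equation}
The slopes of $G^+$ are $-3<\mu<3$, and its total degree and total mass are zero, as required. By \eqref{key}, the isomorphism classes of filtered bundles of type $G_v$ are those of the complexes \eqref{monad} for $S_v$ with $\alpha$ injective, $\beta$ surjective and cohomology $H_v$.

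\begin{lemma}\label{stability}
Such a complex is (semi)stable if and only if the corresponding filtered bundle is.
\end{lemma}

\begin{proof}
Take a subcomplex, and let $V'\cong\cO^{d_0'}$ be its middle term. Then $r_1^+\geq d_{-1}'$ and $r_3^+\leq d_1'$. By \eqref{degree},
\begin{align*}
0=\deg V'&\leq\mu d_0'-(3+\mu)r_1^++(3-\mu)r_3^+\\
&\leq\mu d_0'-(3+\mu)d_{-1}'+(3-\mu)d_1'=\tfrac3r(r'c_1-rc_1').
\end{align*}
So $rc_1'-r'c_1\leq0$ always. Equality holds exactly when $V'$ is admissible, $r_1^+=d_{-1}'$ and $r_3^+=d_1'$.

Every admissible $V'$ arises in this way. Indeed, it has degree zero in a trivial bundle, and its first and third graded pieces have the same slopes as the sums of copies of $\cL_v^*$ and $\overline{\mathsf L}_v$ that contain them. All three are therefore defined by vector subspaces.

Finally, suppose that $rc_1'=r'c_1$. Since $d_1'=c_1'+r'-\chi'$, we have
\[
\wt V'=3t(p)\Big(d_1'-\frac{r'd_1}r\Big)=\frac{3t(p)}r\,(r'\chi-r\chi').
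\]
As $t(p)>0$, the two stability conditions agree.
\end{proof}

\begin{thm}\label{main}
Let $\cN$ be the moduli space for the type \eqref{type}. For every $v\in S^2_+$, scattering is a biholomorphism $(\cN,I_v)\to\cM_{S_v}(H_v)$. The metric on $\cN$ is complete if every semistable $S$-module with the given invariants and with restriction $H$ is stable.
\end{thm}

\begin{proof}
The map is bijective by Theorem~\ref{bijection}, Lemma~\ref{stability} and Proposition~\ref{NSfacts}(1). Take a local holomorphic section of $q_v$. Lemma~\ref{levinson} identifies $V$ with $\cO^{d_0}$, and its graded pieces with their models, holomorphically in the parameter. So the maps $\alpha$ and $\beta$ vary holomorphically, and our bijection is holomorphic.

For the inverse, lift $\cM_{S_v}(H_v)$ locally to a holomorphic family of complexes, using Proposition~\ref{NSfacts}(2). The base is reduced and all the cohomology bundles are isomorphic to $H_v$. By Grauert's base change theorem, the isomorphisms can locally be chosen holomorphically. A partition of unity on $E_v$ then gives smooth splittings that are holomorphic in the parameter. Thus the inverse is holomorphic, by Construction~\ref{model} and Lemma~\ref{charts}(2). In particular $\cM_{S_v}(H_v)$ is smooth.

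Completeness follows from Theorem~\ref{complete} and Lemma~\ref{stability}, applied with $v=v_0$.
\end{proof}

\begin{prop}\label{forms}
Under this biholomorphism, the holomorphic symplectic form of $(\cN,I_v)$ is a nonzero constant multiple of the form of \cite[Theorem~9.4]{NS}.
\end{prop}

\begin{proof}
Let $\Omega_X$ be a constant holomorphic $2$-form on $(X,I_v)$ and let $dz$ be a holomorphic $1$-form on $E_v$, both nonzero. Up to a constant, the pullback by $q_v$ of the symplectic form of $\cN$ is
\[
\Omega(a,a')=\int_X\tr(a\wedge a')\wedge\Omega_X .
\]
This holds at a monopole by \eqref{hodge}, and elsewhere by $\cG_\C$-invariance.

A tangent vector to $\cM_{S_v}(H_v)$ comes from a curve of filtrations $g_\epsilon V_\bullet^+$ of the fixed bundle $V$, where the smooth automorphisms $g_\epsilon$ induce holomorphic isomorphisms on the graded pieces. The derivative $u$ of $g_\epsilon$ has $\dbar u$ valued in $\mathfrak n$. Construction~\ref{model} turns this vector into $a=\dbar(\eta u)$, where $\eta(t)$ is $0$ for $t\ll0$ and $1$ for $t\gg0$. For two such vectors,
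\[
\Omega(a,a')=\int_X\eta\,d\eta\wedge\tr(u\,\dbar u'-u'\,\dbar u)\wedge\Omega_X=\kappa\int_{E_v}\tr(u\,\dbar u')\wedge dz,
\]
where $\kappa\neq0$ is a constant.

On the other hand, the functional $\tr(u\,\cdot\,)$ is a holomorphic section of $\fp^*$, with smooth lift $(u,0)$ in \eqref{poisson}. The connecting homomorphism sends it to $[\dbar u]\in H^1(\fp)$, which is the class of our tangent vector. So the symplectic form induced by the Poisson tensor is $\pm\int\tr(u\,\dbar u')\wedge dz$.
\end{proof}

This proves Theorem~\ref{intro-main}. For its last assertions, note that the lifts of $p$ to $\R^3$ point in infinitely many directions, and that a strictly semistable module has a submodule of smaller rank with proportional invariants.

\begin{corollary}\label{rank-one}
Let $\cN_n$ be the space $\cN$ for the invariants $(1,0,1-n)$ and the bundle $H=(\cL\otimes\baL^*)^{\otimes n}$. Then $\cN_n$ is a connected, complete hyperk\"ahler manifold of real dimension $4n$, and $(\cN_n,I_v)\cong(\bP_{S_v}\sm E_v)^{[n]}$ for all $v\in S^2_+$.
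\end{corollary}

\begin{proof}
Here $d_{\pm1}=n$ and $\mathsf H=(\mathsf L\otimes\overline{\mathsf L}^*)^{\otimes n}$. So Theorem~\ref{main} and Proposition~\ref{NSfacts}(3) apply for every $v$. One of the resulting spaces is the Hilbert scheme of a connected surface, which is connected.
\end{proof}

\section{Integrable Systems}\label{sec-int}

In this section we identify $(\cN_n,I_v)$ when $v=\gamma/\ell$, where $\gamma\in\Gamma$ is primitive and $\ell=|\gamma|$. We build a compactified Jacobian, map it to $\cN_n$, and use connectedness to see that nothing is missed.

\subsection{Spectral Curves}
Rotate the horizontal coordinates so that $v=\partial_x$, and extend $\gamma$ to a basis $\gamma,\gamma'$ of $\Gamma$. The function $z=e^{\ell(t-iy)}$ is well defined and $I_v$-holomorphic on $X$. Let $u$ be the linear function of $x,y$ with $u(\gamma)=1$ and $u(\gamma')=0$. Then $(z,u)$ identifies $T$ with $\C^*\times\R/\mathbb Z$.

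An invariant holomorphic bundle on $(X,I_v)$ is the same as a holomorphic bundle $\cV$ on $\C^*$ with an automorphism $\rho$. Here $\cV$ is the restriction to $u=0$, and $\rho$ is the monodromy of \eqref{scatter}. The \emph{spectral curve} is $\det(w-\rho(z))=0$, as in \cite{CW}.

For a homogeneous monopole of rank one we have $|\rho|=e^{\ell(\mu t+\beta)}$. So $\rho=az^\mu$ with $|a|=e^{\ell\beta}$. The monodromies of $\mathsf O$, $\mathsf L^*$, $\mathsf H$ and $\overline{\mathsf L}$ are therefore $a_iz^{\mu_i}$ for $i=0,1,2,3$, where
\begin{equation}\label{constants}
(\mu_0,\dots,\mu_3)=(0,-3,0,3),\quad a_0=1,\quad a_2=(a_1a_3)^{-n},\quad|a_1a_3|=e^{3\ell t(p)}>1 .
\end{equation}

Take a smooth projective toric surface with coordinates $z,w$, whose fan contains the rays
\[
(\operatorname{ord}z,\operatorname{ord}w)=(1,0),\ (-1,3),\ (-1,0),\ (-1,-3),\ (0,1),\ (0,-1).
\]
Let $D_0,\dots,D_3$ be the divisors of the first four rays. The function $wz^{-\mu_i}$ is a coordinate on $D_i$. For $i=0,1,3$, blow up the point of $D_i$ where this coordinate equals $a_i$. Call the resulting surface $Y$ and the exceptional curves $e_i$. The strict transform $D$ of the toric boundary is an anticanonical cycle of rational curves.

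\begin{lemma}\label{curves}
There is an affine space $B\cong\C^n$ of polynomials in $z,w$, monic of degree $2n+1$ in $w$, that define curves $C\subset Y$ with the following properties.
\begin{enumerate}
\item $C$ is integral of arithmetic genus $n$, and $z:C\to\bP^1$ is finite.
\item $C\cdot e_0=2n+1$ and $C\cdot e_1=C\cdot e_3=n$.
\item $C$ meets $D$ only at the point $q\in D_2$ where $w=a_2$, and does so transversally.
\end{enumerate}
\end{lemma}

\begin{proof}
The triangle with vertices $(0,0),(0,2),(3,1)$ defines a line bundle on the toric surface. It has degrees $2,1,1$ on $D_0,D_1,D_3$ and degree zero on the other boundary curves. The interior monomial $z^2w$ is a section that vanishes on the whole boundary, with multiplicities $2,1,1$ on $D_0,D_1,D_3$. Let $\Theta$ be the strict transform of its divisor. Then $\Theta$ has support $D$ and has intersection number zero with every component of $D$. Its intersection numbers with $e_0,e_1,e_3$ are $2,1,1$.

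Let $R$ be the strict transform of $\{w=1\}$. Then $R^2=-1$ and $R\cdot\Theta=R\cdot e_0=1$, and $R$ meets $D$ once, on $D_2$. The divisor $N=n\Theta+R$ is nef, with $N^2=2n-1$ and $K_Y\cdot N=-1$. So it has arithmetic genus $n$. By Kawamata--Viehweg vanishing and Riemann--Roch,
\[
H^1(Y,N-D)=0,\qquad\dim H^0(Y,N-D)=n .
\]
The bundle $\cO(N)|_D$ has degree one on $D_2$ and degree zero on the other components. It therefore has a single section up to scale, which vanishes only at one smooth point $q$ of $D$, lying on $D_2$. Let $B$ be the affine space of lifts of this section to $Y$.

The Newton polygons of these lifts lie in the quadrilateral with vertices $(0,0)$, $(3n,n)$, $(3n,n+1)$, $(0,2n+1)$. The coefficient of $w^{2n+1}$ is a nonzero constant determined by the restriction to $D$, and we scale it to be $1$. Each curve $C$ in $B$ meets $D$ only at $q$, transversally. Every component of every fibre of $z$ meets $D$ somewhere other than $q$, so $z|_C$ is finite. Part (2) follows from the intersection numbers above.

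Exactly one component of $C$ passes through $q$, and it has multiplicity one. Suppose that $C'$ is another component, and put $m_i=C'\cdot e_i$. The norm of $w$ from $C'$ to $\bP^1$ is invertible on $\C^*$ and equals $1$ at $z=0$. Hence it is identically $1$. At infinity it is asymptotic to $(a_1z^{-3})^{m_1}(a_3z^3)^{m_3}$. So $m_1=m_3>0$ and $(a_1a_3)^{m_1}=1$, contrary to \eqref{constants}. Thus $C$ is integral. The same argument applied to $C$ gives $w(q)=a_2$.
\end{proof}

\subsection{The Compactified Jacobian}
Let $\cJ$ parametrize pairs $(C,\cF)$, where $C\in B$ and $\cF$ is a torsion-free sheaf of rank one on $C$ with $\chi(\cF)=2n+1$. By \cite{AK,AIK}, $\cJ$ is projective and flat over $B$, with integral fibres of dimension $n$. The section $q$ provides a universal sheaf. In particular, $\cJ$ is an integral variety of dimension $2n$.

\begin{lemma}\label{jacobian}
There is an injective holomorphic map $j:\cJ\to(\cN_n,I_v)$ such that $j(C,\cF)$ has spectral curve $C$.
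\end{lemma}

\begin{proof}
The bundle $\cV=z_*\cF$ on $\bP^1$ has rank $2n+1$ and degree zero. Let $\rho$ be multiplication by $w$. Near $z=\infty$ the curve $C$ falls into three pieces, lying near $e_1$, $q$ and $e_3$. Accordingly $\cV=\cV_1\oplus\cV_2\oplus\cV_3$ there, with ranks $n,1,n$. Near $z=0$ put $\cV_0=\cV$.

The function $(w-1)/z$ is regular near $e_0\sm D$. For $i=1,3$ the function $z(wz^{-\mu_i}-a_i)$ is regular near $e_i\sm D$, and for $i=2$ it is regular on $C$ near $q$. In holomorphic frames at $0$ and $\infty$, we therefore have
\[
\rho|_{\cV_i}=a_iz^{\mu_i}e^{Q_i(z)},
\]
where $Q_i$ is a holomorphic matrix that vanishes at the point in question.

Fix holomorphic trivializations of the line bundles on $\C^*$ defined by $\mathsf L$ and $\overline{\mathsf L}$, and use the induced trivializations for $\mathsf L^*$ and $\mathsf H$. Use the constant one for $\mathsf O$. The frames then identify the bundle on $X$ defined by $(\cV,\rho)$, on its two ends, with $G^\pm$ equipped with the operator
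\[
\dbar_{G^\pm}-\bigoplus_iQ_i(z)\,\dbar u .
\]
Extend the metrics of $G^\pm$ over the rest of $X$, and let $A'$ be the Chern connection. It differs from the model by $O(e^{-\ell|t|})$ together with all derivatives, and $\ell\geq\lambda$.

We check that $A'$ is analytically stable. Since $C$ is integral, $\cV|_{\C^*}$ has no proper nonzero $\rho$-invariant holomorphic subbundle. Next, $\det\rho=1$ by the proof of Lemma~\ref{curves}. So a nowhere vanishing section $s$ of the trivial bundle $\det\cV$ on $\bP^1$ gives a holomorphic section on $X$. By our choice of trivializations, the determinants of the frames have norm one on the ends. Hence $d\log|s|$ decays exponentially, and the total analytic degree is $-\int\Delta\log|s|=0$.

Proposition~\ref{existence} now gives a monopole $j(C,\cF)$. It is irreducible because there are no invariant subbundles, and it is independent of the frames by Lemma~\ref{charts}(1). Locally on $\cJ$ the frames can be chosen holomorphically. A partition of unity extends the identifications on the ends over the compact middle part, holomorphically in the parameter. So $A'$ varies holomorphically in $\cZ_v^s$, and $j$ is holomorphic.

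Suppose that two points of $\cJ$ have the same image. The corresponding pairs $(\cV,\rho)$ are then isomorphic over $\C^*$, by a map that is bounded with bounded inverse in the model metrics. For large $|z|$ the three blocks have disjoint spectra, so this map preserves them. Within a block the model metric is a scalar function times the standard one. Thus the matrix entries of the map and its inverse are bounded, and the isomorphism extends over $\bP^1$. It commutes with $w$, so the two points coincide.
\end{proof}

\begin{thm}\label{integrable}
The map $j:\cJ\to(\cN_n,I_v)$ is a biholomorphism. The resulting proper holomorphic map $\cN_n\to B\cong\C^n$ has Lagrangian fibres, and its general fibre is an abelian variety. For every unit vector $v'\perp v$, and in particular for $v'=v_0$, the fibres are special Lagrangian in $(\cN_n,I_{v'})$ at their smooth points.
\end{thm}

\begin{proof}
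An injective holomorphic map from a reduced space of pure dimension $2n$ to a manifold of the same dimension is an open embedding. So $j$ is an open embedding.

Its image is also closed. Indeed, $\det(w-\rho(z))$ depends continuously on the monopole. If a sequence $j(x_m)$ converges in $\cN_n$, then the images of the $x_m$ converge in the affine space $B$. Since $\cJ\to B$ is proper, a subsequence of the $x_m$ converges. As $\cN_n$ is connected, $j$ is onto.

The smooth points of a fibre are the line bundles $\cF$, and the tangent space there is $H^1(C,\cO_C)$. This space is spanned by $(0,1)$-forms supported in small discs on which $z$ is a coordinate and $w$ is a simple eigenvalue of $\rho$. The corresponding tangent vectors to $\cZ_v$ have the form $f\,d\bar z$, with $f$ an endomorphism. The wedge product of two such forms is zero. By the formula for $\Omega$ in the proof of Proposition~\ref{forms}, which holds for all $v\in S^2$, the fibres are Lagrangian. A smooth fibre is then a complex torus by Liouville's theorem, and it is projective.

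Finally, let $v''=v\times v'$. The holomorphic symplectic form for $I_v$ is proportional to $\omega_{v'}+i\omega_{v''}$, so both $\omega_{v'}$ and $\omega_{v''}$ vanish on the fibres. The holomorphic volume form $(\omega_{v''}+i\omega_v)^n$ for $I_{v'}$ therefore restricts to $i^n\omega_v^n$, which has constant phase.
\end{proof}

\end{document}
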